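# Classification of primitive ideals of Yangians and shifted Yangians

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the primitive ideals of the Yangian $Y(\mathfrak g)$ of an arbitrary finite-dimensional simple complex Lie algebra, and of all shifted Yangians $Y_\mu$. The nonzero primitive ideals of $Y_\mu$ correspond bijectively to the finite-dimensional simple modules over the algebras $Y_\nu$ with $\nu\ge\mu$. Every proper primitive quotient is Noetherian, and its ring of fractions is a matrix algebra over a Weyl skew field. The size of the matrices is the dimension of the corresponding module. We prove Duflo's Theorem for $Y(\mathfrak g)$ and give an algorithm of Robinson–Schensted type which computes the annihilator of every simple highest weight module.

## 1. Introduction

The aim of this paper is to extend the classification of primitive ideals from enveloping algebras to Yangians.

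For a finite-dimensional simple Lie algebra $\mathfrak g$, the classification has two parts. First, Duflo [Du] proved that every primitive ideal of $U(\mathfrak g)$ is the annihilator of a simple highest weight module. Second, one must decide when two such annihilators agree. In the classical types this was done by Joseph [J] and by Barbasch and Vogan [BV], using the Robinson–Schensted algorithm.

There are two natural ways to let the rank tend to infinity. The first is to take the union of the enveloping algebras. The resulting primitive ideals were classified by Penkov and Petukhov [PP] for $\mathfrak{sl}(\infty)$, and by Fadeev [Fa] for $\mathfrak o(\infty)$ and $\mathfrak{sp}(\infty)$. Their tool is the notion of a coherent local system, which records the constituents of restrictions but not their multiplicities. Only countably many primitive ideals survive this limit.

The second way, due to Olshanski [O], keeps the multiplicity spaces. One takes the limit of the centralizers $U(\mathfrak{gl}(n+N))^{\mathfrak{gl}(N)}$ and obtains, up to a central factor, the Yangian of $\mathfrak{gl}(n)$. This limit retains the finite-dimensional theory, since $U(\mathfrak{gl}(n))$ is a quotient of it. A Yangian $Y(\mathfrak g)$, deforming $U(\mathfrak g[t])$, exists for every $\mathfrak g$. It is the member $Y_0$ of a family of shifted Yangians $Y_\mu$ indexed by coweights. Their quotients include the finite $W$-algebras of type $A$ [BK] and the quantized slices in the affine Grassmannian [KWWY, BFN]. The algebra $Y(\mathfrak g)$ has trivial center and is not Noetherian, so the classical methods do not apply to it. I know of no earlier classification of its primitive ideals, even for $\mathfrak g=\mathfrak{sl}(2)$.

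Here is the answer. The highest weights of $Y_\mu$ are tuples $\phi=(\phi_i(u))$ of Laurent series in $u^{-1}$ with leading terms $u^{\langle\mu,\alpha_i\rangle}$. We say that such a weight has *degree* $\mu$. It is *rational* if every $\phi_i$ is a rational function. It is *dominant* if
$$\phi_i(u)=Q_i(u)\,\frac{P_i(u+d_i)}{P_i(u)},\qquad d_i=(\alpha_i,\alpha_i)/2,$$
for monic polynomials $P_i,Q_i$. Dominant weights are the highest weights of the finite-dimensional simple modules. In Subsection 2.3 we define an algorithm which turns a rational weight $\phi$ into a dominant weight $\phi^+$. We write $\nu\ge\mu$ if $\nu-\mu$ is a sum of simple coroots.

**Main Theorem.** *Let $\mathfrak g$ be a finite-dimensional simple Lie algebra and $\mu$ a coweight.*

*a) There is an explicit bijection $\psi\mapsto I_\mu(\psi)$ from the dominant weights of all degrees $\nu\ge\mu$ to the nonzero primitive ideals of $Y_\mu$.*

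*b) Suppose that $\nu-\mu$ is a sum of $N$ simple coroots. Then $Y_\mu/I_\mu(\psi)$ is Noetherian, of Gelfand–Kirillov dimension $2N$. Its ring of fractions is the algebra of matrices of size $\dim L(\psi)$ over the $N$th Weyl skew field.*

*c) The annihilator of the simple highest weight module $L(\phi)$ is $I_\mu(\phi^+)$ if $\phi$ is rational, and is zero otherwise.*

*d) If $\mu$ is dominant, in particular for $Y(\mathfrak g)$, every primitive ideal is the annihilator of a simple highest weight module.*

For example, let $\mathfrak g=\mathfrak{sl}(2)$, $d_1=1$ and $\phi=\frac{u(u-7)}{(u-2)(u-4)}$. The algorithm matches poles with zeros lying to their left. The pole $2$ is matched with the zero $0$. The pole $4$ is unmatched and is replaced by a zero at $5$. Thus $\phi^+=\frac{u(u-5)(u-7)}{u-2}$, and the primitive quotient has Gelfand–Kirillov dimension $2$ and Goldie rank $3$.

For quotients which are finite $W$-algebras of type $A$, the primitive ideals are known from [J, BK, Lo]. For $U(\mathfrak{sl}(n))$, the description of the ring of fractions is due to Premet [Pr].

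Several ingredients of the proof also come from earlier work. In simply laced types, the steps of our algorithm are the raising operators of Nakajima's monomial crystal [N], whose role in category $\mathcal O$ was established in [KTWWY]. Kamnitzer, Pham and Weekes [KPW] related $Y_\mu$ to $Y_{\mu+\alpha_i^\vee}$ by Hamiltonian reduction. We prove the version we need directly, combining the difference operators of [GKLO] with the Drinfeld coproduct as in [GT]. Proposition 3.1 adapts a growth theorem of Biswal and Sierra [BS] for current algebras; see also [PS] for ideals in enveloping algebras of loop algebras. Hernandez and Zhang [HZ] showed that simple modules in category $\mathcal O$ factor through truncated shifted Yangians. The main new step, Theorem 4.3, obtains such a truncation for every simple module with nonzero annihilator.

Section 2 contains definitions and known facts. In Section 3 we induce ideals from $Y_{\mu+\alpha_i^\vee}$ to $Y_\mu$. In Section 4 we prove that every nonzero primitive ideal is induced from an ideal of finite codimension. Section 5 computes annihilators, and Section 6 completes the classification.

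## 2. Preliminaries

The ground field is $\mathbb C$, and ideals of associative algebras are two-sided.

### 2.1. Shifted Yangians

Normalize the invariant form so that the numbers $b_{ij}=(\alpha_i,\alpha_j)/2$ are rational. Put $d_i=b_{ii}$, $c_{ij}=2b_{ij}/d_i$ and $\mu_i=\langle\mu,\alpha_i\rangle$. Let $\mathsf h$ be the Coxeter number.

**Definition 2.1.** The algebra $Y_\mu$ is generated by elements $x_j^\pm[p]$, linear in $p\in\mathbb C[z]$, and by the commuting coefficients of series $h_j(u)=u^{\mu_j}+(\text{lower powers})$. The relations are
$$h_j(u)\,x_k^\pm[(u-z\mp b_{jk})p]=x_k^\pm[(u-z\pm b_{jk})p]\,h_j(u),\tag{Y1}$$
$$[x_j^\pm[zp],x_k^\pm[q]]-[x_j^\pm[p],x_k^\pm[zq]]=\pm b_{jk}\big(x_j^\pm[p]x_k^\pm[q]+x_k^\pm[q]x_j^\pm[p]\big),\tag{Y2}$$
$$[x_j^+[p],x_k^-[q]]=\delta_{jk}\operatorname{Res}\,p(u)q(u)h_j(u),\tag{Y3}$$
$$(\operatorname{ad}x_j^\pm[1])^{1-c_{jk}}x_k^\pm[1]=0\quad(j\ne k).\tag{Y4}$$
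Here $\operatorname{Res}$ is the coefficient of $u^{-1}$. We put $e_j=x_j^+[1]$ and $f_j=x_j^-[1]$.

There is an anti-automorphism $\sigma$ which fixes $h_j(u)$ and interchanges $x_j^+[p]$ with $x_j^-[p]$.

Take logarithms in (Y1) and use the invertibility of $(b_{jk})$. This shows that the coefficients of the series $\log(u^{-\mu_j}h_j(u))$ span the same space as elements $\theta_j[p]$, linear in $p$, which satisfy
$$[\theta_j[p],x_k^\pm[q]]=\pm\delta_{jk}\,x_k^\pm[pq].\tag{1}$$
The $\theta_j[1]$ grade $Y_\mu$ by the root lattice, so all ideals are graded.

A product of $n$ generators of the same sign depends linearly on a polynomial in $z_1,\dots,z_n$. By (1), repeated commutators with the $\theta_j[p]$ multiply this polynomial by any polynomial which is symmetric in the variables attached to each node. We call the result a *symmetric multiple*.

Let $Y^\pm$ and $Y^0$ be the subalgebras generated by the $x_j^\pm[p]$ and by the $\theta_j[p]$, and let $Y^{\le0}=Y^-Y^0$. We use the Poincaré–Birkhoff–Witt Theorem in the following form.

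**Theorem 2.2** ([Le, FKPRW]; see also [HZ]). *Multiplication $Y^-\otimes Y^0\otimes Y^+\to Y_\mu$ is bijective. The algebra $Y^0$ is polynomial in the $\theta_j[z^k]$. The algebras $Y^\pm$ do not depend on $\mu$, and $\operatorname{gr}Y^\pm=U(\mathfrak n^\pm[t])$ for the filtration $\deg x_j^\pm[z^k]=k$.*

Fix an integer $m_0>\max|\mu_j|$. The *contracted filtration* of $Y_\mu$ is given by $\deg\theta_j[z^k]=k$ and $\deg x_j^\pm[z^k]=k+m_0$. The right side of (Y3) then has lower degree than the left. Hence the associated graded algebra is $U(\mathfrak l)$, where
$$\mathfrak l=\mathfrak h[t]\ltimes(\mathfrak n^+[t]\oplus\mathfrak n^-[t]),\qquad[\mathfrak n^+[t],\mathfrak n^-[t]]=0 .$$

A *weight* of degree $\mu$ is a character $\phi$ of $Y^0$, identified with the tuple $\phi_j(u)=\phi(h_j(u))$. Multiplying tuples adds their values on the $\theta_j[p]$. Let $\operatorname{hc}\colon Y_\mu\to Y^0$ be the projection defined by Theorem 2.2. As usual,
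$$J\subset\operatorname{Ann}L(\phi)\iff\phi(\operatorname{hc}J)=0\tag{2}$$
for every ideal $J$.

### 2.2. Rational ideals

**Definition 2.3.** A prime ideal $P$ with quotient $B$ is *rational* if every bimodule map from a nonzero ideal of $B$ to $B$ is a scalar.

Primitive ideals of $Y_\mu$ are rational. Indeed, a bimodule map $\eta$ defines an endomorphism $\sum b_kv_k\mapsto\sum\eta(b_k)v_k$ of a faithful simple module. This is well defined because $b\,\eta(b')=\eta(b)b'$, and it is scalar because the module has countable dimension. If $B$ is prime and Noetherian, rationality means that its ring of fractions has center $\mathbb C$.

For a proper ideal $J$ of $Y_\mu$, put
$$\delta(J)=\operatorname{GKdim}Y^0/(J\cap Y^0).$$
This is the supremum of the transcendence degrees $\dim\mathfrak p$ of the domains $Y^0/\mathfrak p$, over primes $\mathfrak p\supset J\cap Y^0$.

**Lemma 2.4.** *Let $\mathfrak p\subset Y^0$ be a prime with $\dim\mathfrak p<\infty$. Consider a homomorphism $Y^0\to(Y^0/\mathfrak p)[z]$ of the form $\theta_j[p]\mapsto\theta_j[p]+\gamma_{j,p}(z)$, where the $\gamma_{j,p}\in\mathbb C[z]$ have unbounded degrees. Its kernel $\mathfrak q$ satisfies $\dim\mathfrak q=\dim\mathfrak p+1$.*

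*Proof.* Clearly $\dim\mathfrak q\le\dim\mathfrak p+1$. For each $z\in\mathbb C$, the translate of $\mathfrak p$ by the vector $\gamma(z)$ contains $\mathfrak q$. If $\dim\mathfrak q=\dim\mathfrak p$, all these translates equal $\mathfrak q$. Then $\mathfrak p$ is invariant under translations by the span of the vectors $\gamma(z)-\gamma(z')$. This span is infinite-dimensional, which contradicts $\dim\mathfrak p<\infty$. ∎

### 2.3. The raising algorithm

Put
$$a_{ii}(v)=\frac1{v(v+d_i)},\qquad a_{ij}(v)=\prod_{l=1}^{-c_{ij}}(v+b_{ij}+ld_i)\quad(j\ne i).$$
For all $i,j$ we have
$$(v+b_{ij})\,a_{ij}(v)=(v-b_{ij})\,a_{ij}(v-d_i).\tag{3}$$
For $s\in\mathbb C$, the tuple $\mathbf a_{i,s}=(a_{ij}(u-s))_j$ is a weight of degree $-\alpha_i^\vee$.

**Definition 2.5.** Let $\phi$ be rational, and let $m(a)$ be the order of $\phi_i$ at $a$. The point $a$ is a *free pole* of $\phi_i$ if $\sum_{l=0}^km(a-ld_i)<0$ for all $k\ge0$. It is a *free zero* if $\sum_{l=0}^km(a+ld_i)>0$ for all $k\ge0$. If $a$ is the last free pole of $\phi_i$ in the progression $a+d_i\mathbb Z$, the passage from $\phi$ to
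$$\phi'=\phi/\mathbf a_{i,a+d_i}$$
is a *raising step* at $i$.

Consider the partial sums $\sum_{l\ge0}m(x-ld_i)$ along the progression. The last free pole is the first point where they attain their minimum. The first free zero immediately follows the last such point. Since $\phi_i'=(u-a)(u-a-d_i)\phi_i$, we obtain the following facts.

- The point $a$ is the last free pole of $\phi_i$ in its progression if and only if $a+d_i$ is the first free zero of $\phi_i'$ there.
- A component of positive degree has a free zero.
- A rational weight is dominant if and only if no component has a free pole.

The algorithm applies raising steps as long as possible. We will see that it terminates, and that its output $\phi^+$ is independent of the choices made.

## 3. Induced ideals

In this section we show that inverting $f_i$ turns $Y_\mu$ into the tensor product of $Y_{\mu+\alpha_i^\vee}$ with a localized Weyl algebra.

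### 3.1. Growth of proper quotients

**Proposition 3.1.** *If $\mu$ is dominant and $J\ne0$, then $\operatorname{GKdim}Y_\mu/J<\infty$.*

*Proof.* Assign *loop degree* $k$ to $\theta_j[z^k]$ and $x_j^-[z^k]$, and $k+\mu_j$ to $x_j^+[z^k]$. By Theorem 2.2, the associated graded algebra is the enveloping algebra of
$$\mathfrak g_\mu=\mathfrak n^-[t]\oplus\mathfrak h[t]\oplus\bigoplus_{\alpha>0}t^{\langle\mu,\alpha\rangle}\mathfrak g^\alpha[t]\subset\mathfrak g[t].$$
Lift a homogeneous basis of $\mathfrak g_\mu$ to iterated commutators of generators.

Increasing the degree of every generator by one gives another filtration compatible with (Y1)–(Y3). Therefore the commutator of lifts of loop degrees $k,l$ is the lift of their bracket plus ordered monomials of loop degree $k+l-n$, where $n\ge1$, and of length at most $n+2\mathsf h$. Now give a lift of loop degree $k$ the degree $k+1/(2\mathsf h+1)$. We obtain a filtration by finite-dimensional spaces whose associated graded algebra is $S(\mathfrak g_\mu)$, with its linear Poisson bracket.

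Pass from $\operatorname{gr}J$ to components of maximal length. This gives a nonzero $\mathfrak g_\mu$-stable ideal $\bar J\subset S(\mathfrak g_\mu)$, graded by length and loop degree, with the same Hilbert function. We may assume that $\bar J$ is proper. Choose $n\geq 1$ with $\bar J\cap S^n\ne0$.

The space $S^n(\mathfrak g[t])=(\mathfrak g^{\otimes n}[t_1,\dots,t_n])^{S_n}$ is a finitely generated module over $\Lambda=\mathbb C[t_1,\dots,t_n]^{S_n}$, and $\Lambda$ commutes with $\mathfrak g_\mu$. At a point with distinct nonzero coordinates, the fiber $\mathfrak g^{\otimes n}$ is simple over $\mathfrak g_\mu$. Hence $\bar J\cap S^n$ contains an element $y\ne0$ whose weight is $n$ times the highest root. It also contains $U(\mathfrak h[t])y=\Lambda y$. The $\mathfrak g_\mu$-module generated by $\Lambda y$ is a $\Lambda$-submodule of full rank. Thus $\bar J\supset\Delta\,S^n(\mathfrak g[t])$ for a nonzero homogeneous $\Delta\in\Lambda$.

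Let $K>\deg\Delta$, and let $v$ run over a Chevalley basis of $\mathfrak g$. If $k_1,\dots,k_n\ge K$ differ pairwise by at least $K$, then $(vt^{k_1})\cdots(vt^{k_n})$ is the lexicographic leading monomial of an element of $\Delta\,S^n(v[t])$. So $S(\mathfrak g_\mu)/\bar J$ is spanned by monomials involving at most $nK\dim\mathfrak g$ distinct variables. Their number grows polynomially with the degree. ∎

### 3.2. Difference operators

Fix $i$. Write $d=d_i$ and $Y'=Y_{\mu+\alpha_i^\vee}$, and mark the generators of $Y'$ by primes. Let
$$\widehat Y'=Y'[\tau^{\pm1}]((w^{-1})),\qquad\tau w=(w+d)\tau,$$
where $\tau$ and $w$ commute with $Y'$.

**Proposition 3.2.** *There is an injective homomorphism $\Phi=\Phi_i\colon Y_\mu\to\widehat Y'$ given by*
$$\begin{aligned}
h_j(u)&\mapsto a_{ij}(u-w)\,h_j'(u),\\
x_j^-[p]&\mapsto x_j'^-[a_{ij}(z-w)p]+\delta_{ij}\,p(w)\tau,\\
x_j^+[p]&\mapsto x_j'^+[p]-\delta_{ij}\,d^{-1}\tau^{-1}p(w)h_i'(w).
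\end{aligned}\tag{4}$$
*The first line is expanded in $u^{-1}$, and the others in $w^{-1}$.*

*Proof.* Relation (Y1) follows from (3) and (Y1) for $Y'$.

In (Y2), the terms without $\tau$ follow from (Y2) for $Y'$. The terms with $\tau^{\pm2}$ cancel because $\tau w=(w+d)\tau$. The terms with $\tau$ cancel by (3), and those with $\tau^{-1}$ cancel by (Y1) at $u=w$.

In (Y3), the terms with $\tau^{-1}$ cancel by (Y1) and (3), and those with $\tau$ cancel trivially. It remains to compare the terms without $\tau$, and only the case $j=k=i$ needs checking. There, for $F=pq\,h_i'$, the required identity is
$$\operatorname{Res}^{u\gg w}F(u)a_{ii}(u-w)=\operatorname{Res}^{w\gg u}F(u)a_{ii}(u-w)+\frac{F(w)-F(w-d)}d .$$
The superscripts indicate the expansions. The identity follows from the partial fraction decomposition of $a_{ii}$.

We now know from (1) that
$$\Phi(\theta_j[p])=\theta_j'[p]+\gamma_{j,p}(w),\qquad\gamma_{j,p}(w+d)-\gamma_{j,p}(w)=\delta_{ij}\,p(w),\tag{5}$$
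for certain polynomials $\gamma_{j,p}$.

To check (Y4), work in the algebra defined by (Y1)–(Y3). Let $m=1-c_{jk}$, and let $X$ and $T$ be the commutator and the anticommutator with $x_j^\pm[1]$. Put $S=X^mx_k^\pm[1]$ and $\theta=\theta_j[z]-m\theta_k[z]$. Relation (Y2) gives $[\operatorname{ad}x_j^\pm[z],X]=\pm d_jTX$, and then
$$[\theta,S]=\Big(mb_{jk}+\binom m2d_j\Big)TX^{m-1}x_k^\pm[1]=0 .$$
Write $\Phi(S)=\sum S_n(w)\tau^n$. The coefficients of $S_0$ are symmetric multiples of the Serre element of $Y'$, so $S_0=0$. Other terms can occur only if $i\in\{j,k\}$. In that case $\Phi(\theta)=\theta'+\gamma(w)$ with $\gamma$ of degree two, and
$$[\theta',S_n]+(\gamma(w)-\gamma(w+nd))S_n=0 .$$
For $n\ne0$, comparing leading terms in $w$ gives $S_n=0$.

By (5), $\Phi$ is injective on $Y^0$, so its image has infinite Gelfand–Kirillov dimension. For $\mu=0$, Proposition 3.1 therefore shows that $\Phi$ is injective. The restriction of $\Phi$ to $Y^{\le0}$ does not depend on $\mu$, so it is always injective. For homogeneous $y\in Y^+$, the element $\Phi(y)$ is the copy of $y$ in $Y'^+$ plus terms with coefficients in $Y'^0Y'^+$ of smaller height. Injectivity for all $\mu$ follows from Theorem 2.2, by considering the $Y^+$-components of maximal height. ∎

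### 3.3. Localization

Put $f=f_i$ and $H=\theta_i[1]$, so that $[H,f]=-f$.

The derivation $\operatorname{ad}f$ is locally nilpotent. On the subalgebra generated by the $x_i^-[p]$, it lowers the filtration of Theorem 2.2. On $x_j^-[p]$ with $j\ne i$, it is nilpotent by (Y4) and (1). It sends $\theta_j[p]$ into $Y^-$ and $x_j^+[p]$ into $Y^0$. Applying $\sigma$ gives the same statement for $\operatorname{ad}e_i$.

Consequently the powers of $f$ form a two-sided denominator set in every quotient of $Y_\mu$. They are regular in $Y_\mu$, which is a domain. Let $D=\mathbb C\langle H,f^{\pm1}\rangle$, the algebra of differential operators on $\mathbb C^\times$.

**Theorem 3.3.** *There is an isomorphism $Y_\mu[f^{-1}]\simeq D\otimes Y'$ which maps $Y^{\le0}[f^{-1}]$ onto $D\otimes Y'^{\le0}$. For each ideal $J'$ of $Y'$, the ideal*
$$\operatorname{Ind}_iJ':=Y_\mu\cap(D\otimes J')$$
*consists of the elements $y$ such that all coefficients of $\Phi(y)$ lie in $J'$.*

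*Proof.* Let $C^f$ be the centralizer of $f$ in $Y_\mu[f^{-1}]$, and $C$ the centralizer of $D$. Since $\operatorname{ad}f$ is locally nilpotent and $[f,Hf^{-1}]=1$, we have $Y_\mu[f^{-1}]=\bigoplus_{k\ge0}C^fH^k$. The grading by $\operatorname{ad}H$ gives $C^f=\bigoplus_nCf^n$. Thus $Y_\mu[f^{-1}]=D\otimes C$.

The element $\Phi(f)=\tau+O(w^{-2})$ is invertible, so $\Phi$ extends injectively to the localization. Let $c\in C^f$, and let $c_kw^k$ be the leading term of $\Phi(c)$. The coefficient of $w^{k-1}$ in $[\Phi(f),\Phi(c)]$ is $kd\,c_k\tau$. Hence $k=0$. The same argument applies modulo $J'$. So $\Phi(c)$ vanishes modulo $J'$ if and only if its constant term does.

For $c\in C$, the constant term has the form $\sum y_n\tau^n$ with $[\theta_i'[1],y_n]=ny_n$. Put $\varphi(c)=\sum y_n$. Then $\varphi\colon C\to Y'$ is an injective homomorphism. Moreover, $\varphi(c)\in J'$ exactly when all coefficients of $\Phi(c)$ lie in $J'$.

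To prove surjectivity, consider the set $\mathcal R$ of series $\sum_{k\le k_0}\Phi(c_k)\Phi(H)^k$ with $c_k\in C^f$. Since $\Phi(H)=w/d+O(1)$, this is a closed subalgebra of $\widehat Y'$. It contains the inverse of each of its elements whose leading coefficient is a nonzero scalar. Comparing leading terms and setting $\tau=1$ gives $\mathcal R\cap Y'\subset\varphi(C)$.

By (5), for every $n\ge1$ the algebra $\mathcal R$ contains an element $w^n+O(1)$. The ratios of consecutive such elements converge to $w$, so $w\in\mathcal R$. Then (5) gives $Y'^0\subset\mathcal R$. Apply the second line of (4) to the series $a_{ij}(z-w)^{-1}p(z)$, placing the powers of $w$ on the left. For $j=i$ this series is a polynomial vanishing at $z=w$, so in all cases we get $x_j'^-[p]\in\mathcal R$. Now (4) gives $\tau^{\pm1}\in\mathcal R$, and finally $x_j'^+[p]\in\mathcal R$. Thus $\varphi$ is onto. Omitting the last step proves the statement about $Y^{\le0}$.

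Since $D$ is simple with center $\mathbb C$, every ideal of $D\otimes C$ is generated by its intersection with $C$. This proves the description of $\operatorname{Ind}_iJ'$. ∎

In particular, every ideal modulo which $f_i$ is regular has the form $\operatorname{Ind}_iJ'$.

**Corollary 3.4.** *If $J'$ is proper and $\delta(J')<\infty$, then $\delta(\operatorname{Ind}_iJ')=\delta(J')+1$. For every $\mu$ and every nonzero proper ideal $J\subset Y_\mu$, we have $\delta(J)<\infty$.*

*Proof.* The first assertion follows from (5) and Lemma 2.4. For dominant $\mu$, the second follows from Proposition 3.1.

Otherwise choose a dominant coweight $\lambda\ge\mu$ and an index $i$ with $\mu_i<0$. Then $\lambda\ge\mu+\alpha_i^\vee$, so we may use induction on the height of $\lambda-\mu$. The kernel of $Y_\mu\to(Y_\mu/J)[f^{-1}]$ is $\operatorname{Ind}_iJ'$ for some $J'\ne0$. It suffices to show that this kernel and $J$ have the same intersection with $Y^0$.

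Let $y\in Y^0$ with $f^ny\in J$, and put $x=x_i^-[z^{-\mu_i-1}]$. Since $x^n$ is a symmetric multiple of $f^n$, we have $x^ny\in J$. By (Y3), $[e_i,x]=1$. If $y\notin J$, let $k$ be maximal with $(\operatorname{ad}e_i)^ky\notin J$. Modulo $J$, the element $(\operatorname{ad}e_i)^{n+k}(x^ny)$ is a nonzero multiple of $(\operatorname{ad}e_i)^ky$. This is a contradiction. ∎

## 4. Primitive quotients of $Y_\mu$

In this section we prove that every nonzero primitive ideal is obtained by repeated induction. For this we need $f_i$ to be either nilpotent or regular in a primitive quotient, which will follow from the Noetherian property.

### 4.1. Truncation

We keep the notation $d=d_i$. Consider the series
$$A_i(u)=\exp\theta_i\Big[\log\Big(1-\frac d{u-z}\Big)\Big]\in1+u^{-1}Y^0[[u^{-1}]] .$$
It commutes with $Y^0$ and with the $x_j^\pm[p]$ for $j\ne i$. By (1),
$$A_i(u)\,x_i^\pm[p]\,A_i(u)^{-1}=x_i^\pm\Big[\Big(1-\frac d{u-z}\Big)^{\pm1}p\Big].\tag{6}$$

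**Lemma 4.1.** *There are $y_1,\dots,y_n\in Y_\mu$ such that $A_i(u)Y_\mu\subset\sum_kY_\mu[u]\,A_i(u)\,y_k$.*

*Proof.* Write $A=A_i(u)$ and $x^\pm(u)=x_i^\pm[1/(u-z)]$. By (6),
$$[e_i,A]=d\,x^+(u)A,\qquad[f_i,A]=-d\,A\,x^-(u).$$
By (Y2), $[x_i^\pm[1],x^\pm(u)]=\mp d\,x^\pm(u)^2$. Hence $(\operatorname{ad}e_i)^2A=(\operatorname{ad}f_i)^2A=0$.

Filter the bimodule $W=Y_\mu[u]\,A\,Y_\mu[u]$ by using the contracted filtration on both sides, with $u$ and $A$ of degree zero. Then $\operatorname{gr}W=U(\mathfrak l)[u]\cdot E$, where $E$ is the adjoint $\mathfrak l$-module generated by the class $\bar A$.

The subalgebra $\mathfrak h[t]$ kills $\bar A$. Clearing denominators in (6) shows that the symbols of the $x_j^\pm[z^k]$ with $k\ge1$ also kill $\bar A$. Therefore the ideal $t^{\mathsf h}\mathfrak l$ kills $E$. The generators of the finite-dimensional Lie algebra $\mathfrak l/t^{\mathsf h}\mathfrak l$ act nilpotently on $\bar A$, hence locally finitely on $E$. The elements of a finite-dimensional Lie algebra which act locally finitely on a given module form a subalgebra [Fe]. So the cyclic module $E$ is finite-dimensional, and $W$ is finitely generated as a left $Y_\mu[u]$-module. ∎

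Let $R$ be a commutative algebra with a prime ideal $\mathfrak p$, and let $M$ be a module over $Y_\mu\otimes R$. We call $v\in M$ *recurrent* if there is $q\in R[z]\setminus\mathfrak p[z]$ such that $x_j^\pm[qp]\,v=0$ for all $j$, both signs and all $p$.

**Lemma 4.2.** *The recurrent vectors form a submodule. Suppose that $v$ is recurrent and that $Y^0$ acts on $v$ through a homomorphism $\chi\colon Y^0\to R$. Then there is a nonzero $g\in R((u^{-1}))$ such that*
$$g(u)A_i(u)\,Y_\mu v\subset M[u].$$

*Proof.* Suppose that $q$ works for $v$. By (1) it works for $\theta_k[p']v$.

Regard $x_j^\pm x_k^\pm v$ as a linear function of a polynomial in $z_1,z_2$. It vanishes on the multiples of $q(z_2)$. By (Y2), it vanishes on the multiples of $(z_1-z_2\mp b_{jk})q(z_1)$. So it vanishes on the multiples of $q(z_1)q(z_1\mp b_{jk})$.

For opposite signs, (Y3) gives
$$x_j^\pm[q^2p]\,x_k^\mp[p']\,v=\pm\delta_{jk}\,\big[x_j^+[qp],x_j^-[qp']\big]v=0 .$$
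The set $R[z]\setminus\mathfrak p[z]$ is closed under products and translations, so the first assertion follows.

For $c\in\mathbb C$ we have
$$q(u+c)\,x_i^\pm\Big[\frac p{u+c-z}\Big]v=x_i^\pm\Big[\frac{q(u+c)-q(z)}{u+c-z}\,p\Big]v .$$
The right side is a polynomial in $u$ with recurrent coefficients. By (6), each $A_iy_kA_i^{-1}$ is a noncommutative polynomial in elements of $Y_\mu$ and in series $x_i^\pm[p/(u+c-z)]$. Hence a single $\tilde q\in R[u]\setminus\mathfrak p[u]$ makes all the series $\tilde q\,A_iy_kA_i^{-1}v$ polynomial. By Lemma 4.1, $g=\tilde q\,\chi(A_i)^{-1}$ has the required property. ∎

**Theorem 4.3.** *Let $P$ be a nonzero rational ideal of $Y_\mu$, and let $B=Y_\mu/P$. For each $i$ there is a nonzero $g_i\in\mathbb C((u^{-1}))$ such that $g_iA_i$ is a polynomial in $u$ over $B$. For the contracted filtration, $\operatorname{gr}B$ is a quotient of $U(\mathfrak l/t^K\mathfrak l)$ for some $K$. In particular, $B$ is Noetherian.*

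*Proof.* Let $R$ be the image of $Y^0$ in $B$, acting on $B$ by right multiplication. By Corollary 3.4 we can choose a prime $\mathfrak p$ of $R$ with $\dim\mathfrak p=\delta(P)$.

We claim that $1\in B$ is recurrent. Fix $j$ and a sign. For $c\in Y^0$, let $\sum c_kz^k$ be the image of $c$ under the substitution $\theta_l[p]\mapsto\theta_l[p]\pm\delta_{lj}p(z)$. By (1),
$$c\,x_j^\pm[p]=\sum_kx_j^\pm[z^kp]\,c_k .$$
By Lemma 2.4 and the maximality of $\dim\mathfrak p$, some $c\in P\cap Y^0$ satisfies $\sum c_kz^k\notin\mathfrak p[z]$. Taking the product of these polynomials over all $j$ and both signs proves the claim.

By Lemma 4.2, the $B$-bimodule
$$G=\{g\in B((u^{-1})):A_i\,B\,g\subset B[u]\}$$
is nonzero. Its nonzero elements have nonnegative degree in $u$. Let $n$ be the least such degree, and let $G_n$ consist of the elements of degree at most $n$.

We now argue as in Martindale's construction of the extended centroid [Ma]. Taking the coefficient of $u^n$ identifies $G_n$ with a nonzero ideal $J$ of $B$. Every other coefficient then defines a bimodule map $J\to B$, which is a scalar by rationality. So $G_n=Jg_i$ for a scalar series $g_i$. The coefficients of negative powers of $u$ in $g_iA_i$ annihilate $J$, and they vanish because $B$ is prime.

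For $k\ge1$, the coefficient of $u^{-k-1}$ in $A_i$ is $-d\,\theta_i[z^k]$ plus terms of lower filtration degree. So $t^K\mathfrak h[t]$ maps to zero in $\operatorname{gr}B$ for large $K$. The Lie ideal which it generates is $t^K\mathfrak l$. ∎

### 4.2. Reduction to finite-dimensional modules

**Proposition 4.4.** *Every nonzero rational ideal $P$ of $Y_\mu$ equals $\operatorname{Ind}_{i_1}\cdots\operatorname{Ind}_{i_N}\operatorname{Ann}L$ for some finite-dimensional simple module $L$.*

*Proof.* We use induction on $\delta(P)$. Let $B=Y_\mu/P$.

Suppose first that some $f_i$ is not nilpotent in $B$. The $f_i$-torsion of $B$ is an ideal. By Theorem 4.3 it is finitely generated as a right ideal, so a single power of $f_i$ annihilates it. Since $B$ is prime, the torsion is zero. Thus $P=\operatorname{Ind}_iP'$ with $P'\ne0$, and $B[f_i^{-1}]=D\otimes(Y'/P')$. This algebra is prime and has the same ring of fractions as $B$. Hence $P'$ is rational, and the induction applies by Corollary 3.4.

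Now suppose that all $f_i$ are nilpotent in $B$. We claim that all $e_i$ are nilpotent too. Otherwise the previous paragraph shows that $\sigma(P)=\operatorname{Ind}_iP'$ for a proper ideal $P'$. By (4), the coefficient of $\tau^{-n}$ in $\Phi_i(e_i^n)$ has a nonzero scalar as its leading coefficient. So $e_i^n\notin\sigma(P)$ for all $n$, which contradicts the nilpotence of $f_i$.

The PBW filtration turns $\operatorname{gr}B$ into a Poisson quotient of $S(\mathfrak l/t^K\mathfrak l)$. Its nilradical is stable under derivations and contains all $e_i$ and $f_i$. It therefore contains the images of $\mathfrak n^\pm[t]$. So $B$ is a finitely generated module over the commutative image of $Y^0$, and satisfies a polynomial identity. A prime PI algebra with center $\mathbb C$ is a matrix algebra over $\mathbb C$, by Posner's Theorem [MR, Chapter 13]. ∎

## 5. Annihilators of simple modules

In this section we realize induced ideals as annihilators, first of generic modules and then of highest weight modules.

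### 5.1. Generic modules

We call a module *recurrent* if $Y^0$ acts locally finitely on it and all its vectors are recurrent for $R=\mathbb C$. Finite-dimensional modules are recurrent, because by (1) the kernel of $p\mapsto x_j^\pm[p]$ is an ideal of $\mathbb C[z]$. By (Y3), the weights of a recurrent module are rational.

**Proposition 5.1.** *If $M$ is a simple recurrent $Y'$-module, then $\operatorname{Ind}_i\operatorname{Ann}M$ is the annihilator of a simple recurrent $Y_\mu$-module. On annihilators of simple recurrent modules, $\operatorname{Ind}_i\operatorname{Ind}_j=\operatorname{Ind}_j\operatorname{Ind}_i$.*

*Proof.* On each vector of $M$, the series in (4) are rational functions of $w$. Choose a countable set $\Sigma\subset\mathbb C$, stable under rational translations, which contains:

- the poles of these functions;
- the roots of recurrence polynomials for a basis of $M$;
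- the zeros and poles of the weights of $M$.

For $s\notin\Sigma$, put
$$M\langle i,s\rangle=\bigoplus_{a\in s+d\mathbb Z}M\epsilon_a,\qquad w\epsilon_a=a\epsilon_a,\quad\tau\epsilon_a=\epsilon_{a-d}.$$
Formulas (4) make this a recurrent $Y_\mu$-module. A rational function with infinitely many zeros vanishes, so by Theorem 3.3 its annihilator is $\operatorname{Ind}_i\operatorname{Ann}M$.

The poles outside $\Sigma$ of an eigenvalue of $h_i(u)$ on $M\epsilon_a$ are exactly $a$ and $a-d$. Hence every submodule is graded by $a$, and is stable under the separate summands in (4). Since $a_{ij}(z-a)$ is invertible modulo the recurrence polynomials, a nonzero submodule contains some $M\epsilon_a$. Applying $\tau$ and the invertible operator $\tau^{-1}h_i'(w)$ shows that it is the whole module.

Finally, let $i\ne j$ and let $s,s'$ be generic. Write $w',\tau'$ for the variables of $\Phi_j$. The substitution
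$$\tau\mapsto a_{ji}(w-w')\,\tau,\qquad\tau'\mapsto a_{ij}(w'-w)^{-1}\tau'$$
carries the formulas for $M\langle j,s'\rangle\langle i,s\rangle$ to those for $M\langle i,s\rangle\langle j,s'\rangle$. The two new operators commute by (3). So the substitution is realized by rescaling the vectors $\epsilon_a\epsilon_{a'}$, and the two modules are isomorphic. ∎

### 5.2. Highest weight modules

Let $\phi$ be rational, and let $v$ be the highest vector of $L(\phi)$. If $q\phi_j$ is a polynomial, then $x_j^-[qp]v$ is singular, hence zero. So $v$ is recurrent. By Lemma 4.2, the graded components of $L(\phi)$ are finite-dimensional. The same lemma shows that $gA_i$ acts polynomially for some nonzero scalar series $g$. In particular,
$$\operatorname{Ann}L(\phi)\ne0 .\tag{7}$$

Let $L_n$ be the component of $L(\phi)$ of degree $-n\alpha_i$. By Theorem 2.2, the component of $Y^-$ of this degree consists of the symmetric multiples of $f_i^n$. So $L_n$ is a cyclic module over $\mathbb C[z_1,\dots,z_n]^{S_n}$, on which $\theta_i[p]$ acts as $\phi(\theta_i[p])-\sum p(z_l)$.

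**Lemma 5.2.** *Let $a$ be a free pole of $\phi_i$, and put $a_l=a-(l-1)d$. For every $n$, the point $\{a_1,\dots,a_n\}$ lies in the support of $L_n$.*

*Proof.* Let $W_n$ be the summand of $L_n$ supported at this point. The $a_l$ are distinct, so the individual variables $z_l$ act on $W_n$, with $z_l-a_l$ nilpotent. On $W_n$ we have
$$h_i(u)=\phi_i(u)\prod_{l=1}^n\frac{u-z_l-d}{u-z_l+d}.$$
Let $k_n$ be the nilpotency order of $z_n-a_n$ on $W_n$, with $k_0=0$. We show by induction that $k_n\ge-\sum_{l\le n}m(a_l)$. For $n\ge1$ this bound is positive, which proves the lemma.

By the induction hypothesis, $h_i(u)$ has on $W_n$ a pole at $a_{n+1}$ of order $k=k_n-m(a_{n+1})\ge1$. Choose a polynomial $p$ which is $1$ to high order at $a_{n+1}$. Require it to vanish to high order at all other poles of $h_i(u)$ and of $x_i^\pm[1/(u-z)]$ on $W_n$.

Then $x_i^-[p]W_n\subset W_{n+1}$. Also $x_i^+[p]W_n=0$, since its weight would be obtained by removing $a_{n+1}$ from $\{a_1,\dots,a_n\}$. By (Y3), the operator $x_i^+[p]\,x_i^-[(z-a_{n+1})^{k-1}p]$ acts on $W_n$ as the leading coefficient of the pole, so it is nonzero. Hence $k_{n+1}\ge k$. ∎

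It follows that a finite-dimensional simple module has dominant highest weight. Conversely, let $\phi$ be dominant, with polynomials $P_j,Q_j$. By Drinfeld's Theorem [Dr], the simple $Y_0$-module with highest weight $(P_j(u+d_j)/P_j(u))_j$ is finite-dimensional. Pull it back along the homomorphism
$$h_j\mapsto Q_jh_j,\qquad x_j^+[p]\mapsto x_j^+[Q_jp],\qquad x_j^-[p]\mapsto x_j^-[p].$$
The result has $L(\phi)$ as a subquotient. We recover the known fact that $\dim L(\phi)<\infty$ if and only if $\phi$ is dominant.

**Proposition 5.3.** *If $\phi'$ is obtained from $\phi$ by a raising step at $i$, then*
$$\operatorname{Ann}L(\phi)=\operatorname{Ind}_i\operatorname{Ann}L(\phi').$$

*Proof.* We have $\phi=\phi'\mathbf a_{i,s}$, where $s$ is a free zero of $\phi_i'$ and $a=s-d$ is a free pole of $\phi_i$.

*The inclusion $\supset$.* For $y\in Y_\mu$ of degree zero, let $r_y(w)$ be obtained by applying $\phi'\circ\operatorname{hc}$ to the coefficients of $\Phi(y)$. If $y\in Y^0$, then $r_y$ is a polynomial with $r_y(s)=\phi(y)$.

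Let $y=y^-y^0y^+$, where $y^\pm\in Y^\pm$ have degrees $\pm\beta\ne0$. By (4), $r_y=0$ unless $\beta=k\alpha_i$. In that case $r_y$ is a polynomial multiple of
$$\phi_i'(w)\,\phi_i'(w+d)\cdots\phi_i'(w+(k-1)d).$$
This product vanishes at the free zero $s$. Thus for every $y$ of degree zero, $r_y$ is a rational function, regular at $s$, with $r_y(s)=\phi(\operatorname{hc}y)$. If $y\in\operatorname{Ind}_i\operatorname{Ann}L(\phi')$, then $r_y=0$. Now apply (2).

*The inclusion $\subset$.* Extend $\phi'$ to a character of $Y'^{\le0}$. Composing it with $\Phi$ makes $V=\bigoplus_{c\in s+d\mathbb Z}\mathbb C\epsilon_c$ a $Y^{\le0}$-module. In it $x_j^-[p]$ acts as $\delta_{ij}p(w)\tau$, and $\epsilon_s$ has weight $\phi$.

The action on $\epsilon_s$ of an element of $Y^-$ of degree $-n\alpha_i$ is given by evaluation at $\{a_1,\dots,a_n\}$. By Lemma 5.2, the assignment $v\mapsto\epsilon_s$ therefore defines a $Y^{\le0}$-map $L(\phi)\to V$. It extends to $L(\phi)[f^{-1}]$, because $f$ is invertible on $V$.

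Identify $Y^{\le0}[f^{-1}]$ with $D\otimes Y'^{\le0}$. An element of the second factor acts on $V$ by an element of $\mathbb C[w][\tau^{\pm1}]$ which commutes with $w$ and $\tau$, that is, by a scalar. By the construction of $\varphi$, this scalar is the value of $\phi'$. So there is a nonzero linear form $\xi$ on $L(\phi)[f^{-1}]$ with $\xi\circ y=\phi'(y)\xi$ for all $y\in Y'^{\le0}$.

The localization of $\operatorname{Ann}L(\phi)$ has the form $D\otimes J'$, and it annihilates $L(\phi)[f^{-1}]$. For $y\in J'$ of degree zero we get $0=\xi\circ y=\phi'(\operatorname{hc}y)\xi$. By (2), $J'\subset\operatorname{Ann}L(\phi')$. ∎

## 6. Classification of primitive ideals of $Y_\mu$

In this section we define the ideals $I_\mu(\psi)$ and prove the Main Theorem.

**Definition 6.1.** Let $\psi$ be a dominant weight of degree $\mu+\beta$, where $\beta=\alpha_{i_1}^\vee+\dots+\alpha_{i_N}^\vee$. Put
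$$I_\mu(\psi)=\operatorname{Ind}_{i_1}\cdots\operatorname{Ind}_{i_N}\operatorname{Ann}L(\psi).$$

This ideal is nonzero by Theorem 3.3. By Proposition 5.1, it does not depend on the order of the indices, and it is the annihilator of the simple module $L(\psi)\langle i_N,s_N\rangle\cdots\langle i_1,s_1\rangle$ for generic $s_1,\dots,s_N$.

**Proposition 6.2.** *The weights vanishing on $I_\mu(\psi)\cap Y^0$ are the products*
$$\chi\,\mathbf a_{i_1,w_1}\cdots\mathbf a_{i_N,w_N},$$
*where $\chi$ is a weight of $L(\psi)$ and $w_1,\dots,w_N\in\mathbb C$. The ideal $I_\mu(\psi)$ determines $\psi$.*

*Proof.* Let $X_\beta$ be the set of products $\mathbf a_{i_1,w_1}\cdots\mathbf a_{i_N,w_N}$. By (5), the values of such a product on the $\theta_j[p]$ are, up to constants, the sums $\sum_{i_k=j}\gamma(w_k)$ with $\gamma$ an arbitrary polynomial. These sums generate the symmetric polynomials. Hence $X_\beta$ is closed and irreducible, and its points are the tuples of multisets $(\{w_k:i_k=j\})_j$.

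By Theorem 3.3, $I_\mu(\psi)\cap Y^0$ is the kernel of the map $Y^0\to\operatorname{End}L(\psi)[w_1,\dots,w_N]$ given by (5). Putting the action of $Y^0$ on $L(\psi)$ in triangular form shows that its zero set is $\bigcup_\chi\chi X_\beta$. The sets $\chi X_\beta$ all have dimension $N$, so they are the irreducible components.

The projection of a component to the coordinates $\theta_j[p]$ has dimension equal to the coefficient of $\alpha_j^\vee$ in $\beta$. So the ideal determines $\beta$.

Suppose that $\chi X_\beta=\chi'X_\beta$. Then $\chi/\chi'$ is given at each node by a finitely supported signed measure of total mass zero. Its sum with any multiset of the prescribed size is again a multiset. Choosing a multiset disjoint from its support shows that the measure is nonnegative, hence zero. So the ideal determines the set of weights of $L(\psi)$, and in particular the highest one. ∎

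*Proof of the Main Theorem.* a) Each $I_\mu(\psi)$ is primitive and nonzero. The map is injective by Proposition 6.2. It is surjective by Proposition 4.4, since primitive ideals are rational.

b) The quotient is Noetherian by Theorem 4.3. At each step of the induction we have $B[f_i^{-1}]=D\otimes B'$, and the last algebra is $\operatorname{End}L(\psi)$. So the ring of fractions is that of $D^{\otimes N}\otimes\operatorname{End}L(\psi)$. Inverting a regular, locally ad-nilpotent element preserves Gelfand–Kirillov dimension [BoK], and tensoring with $D$ raises it by two.

c) Let $\phi$ be rational. By (7) and Corollary 3.4, $\delta(\operatorname{Ann}L(\phi))$ is finite. By Proposition 5.3 and Corollary 3.4, each raising step lowers it by one. So the algorithm terminates, and $\operatorname{Ann}L(\phi)=I_\mu(\phi^+)$. By a), $\phi^+$ is independent of the choices made.

Conversely, suppose that $\operatorname{Ann}L(\phi)\ne0$. Then it equals some $I_\mu(\psi)$, and $\phi$ vanishes on its intersection with $Y^0$. So $\phi$ is rational by Proposition 6.2.

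d) The zero ideal is the annihilator of $L(\phi)$ for any non-rational $\phi$. Let $\phi'$ be a rational weight of degree $\mu+\beta$, where $\beta$ is a nonzero sum of simple coroots. Some $\alpha_i^\vee$ occurring in $\beta$ satisfies $\langle\beta,\alpha_i\rangle>0$. Since $\mu$ is dominant, $\phi_i'$ has positive degree, and hence has a free zero. So $\phi'$ is obtained by a raising step from a weight of degree $\mu+\beta-\alpha_i^\vee$. Starting from $\psi$ and repeating, we find $\phi$ of degree $\mu$ with $\phi^+=\psi$. By c), $I_\mu(\psi)=\operatorname{Ann}L(\phi)$. ∎

**Example.** Let $\mathfrak g=\mathfrak{sp}(2n)$ with $n\ge2$, and normalize $d_1=\dots=d_{n-1}=1$, $d_n=2$. The weight $\phi=(1,\dots,1,\frac{u-1}u)$ extends the highest weight of the Shale–Weil module, which is the source of the nonintegrable ideals in [Fa]. Raising steps at the nodes $n,n-1,\dots,1$ give
$$\phi^+=\Big(u-\frac{n+2}2,\ 1,\ \dots,\ 1\Big).$$
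The module $L(\phi^+)$ is one-dimensional. So $Y(\mathfrak{sp}(2n))/\operatorname{Ann}L(\phi)$ is a domain of Gelfand–Kirillov dimension $2n$, as is the quotient of $U(\mathfrak{sp}(2n))$ by the Joseph ideal.

We close with a consequence for quantized slices in the affine Grassmannian, and more generally for any proper quotient of $Y_\mu$ with $\mu$ dominant. By the Main Theorem, the primitive ideals of such an algebra correspond bijectively to the fibers of the map $\phi\mapsto\phi^+$ on the set of its highest weights. The inclusion order between the ideals $I_\mu(\psi)$, and the analogous classification for twisted Yangians, are not treated here.
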